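\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Compact linear representations of Artin groups of XXL type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Coxeter groups come with a faithful linear representation, but no such construction is known for Artin groups. Given a finite set $S$ and labels $m_{st}=m_{ts}\in\{2,3,\ldots,\infty\}$ for $s\ne t$, the associated Artin group is
$$
A=\big\langle S \;\big|\; \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ whenever } m_{st}<\infty\big\rangle .
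$$
Linearity was proved for braid groups by Bigelow and Krammer \cite{Big,Kra}, and for the groups of spherical type by Cohen--Wales and Digne \cite{CW,Dig}. It also holds for right-angled Artin groups \cite{HsW}, and for Artin groups defined by trees, which are fundamental groups of graph manifolds with boundary \cite{PW}. The general problem is a long-standing one (see for instance the introduction of \cite{Jan}):

\begin{ques}\label{ques}
Is every Artin group linear? Is it at least residually finite?
\end{ques}

We answer both parts for the groups of \emph{XXL type} \cite{Hae}, that is, those with $m_{st}\ge5$ for all $s\ne t$. There is no restriction on the rank, on the parity of the labels, or on which labels are finite. The representations we find have bounded image:

\begin{thm}\label{thm:main}
Every Artin group of XXL type is isomorphic to a subgroup of a compact orthogonal group $\mathrm O(N)$.
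\end{thm}

The classical theorems of Mal'cev and Platonov on finitely generated linear groups now give:

\begin{cor}\label{cor:main}
Every Artin group of XXL type is residually finite, Hopfian, and virtually residually $p$ for all but finitely many primes $p$.
\end{cor}

Most Artin groups are of XXL type. If $|S|=n$ and the labels are chosen independently and uniformly in $\{2,\ldots,M\}$, the probability of this tends to $1$ as $M/n^2\to\infty$ (compare \cite{GV}).

To our knowledge even residual finiteness is new in this generality. The closest earlier results are those of Jankiewicz \cite{Jan}, who proved residual finiteness for three generators and labels at least $4$, apart from the triples $(2k+1,4,4)$, and for certain further graphs. Residual finiteness is also known for even groups of FC type \cite{BMP} and for many triangle-free graphs \cite{Gol}, and the Hopf property is known for generic Artin groups \cite{MS}. Note that an XXL group with three pairwise finite labels is not virtually cocompactly cubulated \cite{HJP}, so the theory of compact special groups does not apply to it. We say nothing here about the labels $2,3,4$, or about linearity over $\BZ$.

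\medskip

The method comes from the work of Barlev and Gelander \cite{BG} on limit groups, which builds on \cite{BGSS}. They start with a nonfaithful homomorphism to a compact group, and twist it along a splitting by elements centralizing the edge group. Baumslag's lemma \cite{Bau} shows that each nontrivial element survives some twist, and Baire's theorem yields a twist which all of them survive. We twist along finitely many mutually crossing families of walls, which we call fences, and the parameters range over a torus. Two things have to be supplied: a Baumslag argument for crossing walls (Section \ref{sec:strategy}), and an initial representation which tells neighboring walls apart (Sections \ref{sec:local} and \ref{sec:proof}).

Other ideas are borrowed as well. Our twists are bendings in the sense of Johnson and Millson \cite{JM}. The use of a leading coefficient to detect reduced words goes back at least to Shalen \cite{Sha}; for recent linearity theorems for graphs of groups see \cite{DT,Wis,WY}. Agol \cite{Ago} embedded right-angled Artin groups in compact Lie groups. Fences are a variant of Wise's walls in small cancellation complexes \cite{Wis04}, and the conditions we put on them imitate those defining special cube complexes \cite{HW08}. Section \ref{sec:local} starts from the retractions of pure Artin groups onto their parabolic subgroups (see \cite{CP}), and uses a combination argument of the kind found in \cite{Git}.

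\tableofcontents

\section{The Davis complex}\label{sec:davis}

From now on all labels are at least $5$. Let $W$ be the Coxeter group, obtained from $A$ by adding the relations $s^2=1$, and let $\pi:A\to W$ be the quotient map. The Davis complex $X$ has vertex set $W$, an edge $\{w,ws\}$ with label $s$ for every $w\in W$ and $s\in S$, and a $2m_{st}$-gon for every coset of a finite subgroup $\langle s,t\rangle$. It is simply connected, and $W$ acts on it from the left. We call its $2$-cells \emph{polygons}; a polygon is determined by any two adjacent edges. Distances are measured in the $1$-skeleton. Fix $R\ge10$ bounding the perimeters of the polygons.

Let $\Gamma$ be the Cayley graph of $A$. The map $\pi$ sends $\Gamma$ onto the $1$-skeleton of $X$, and paths in $X$ can be lifted, though not uniquely. A path in $\Gamma$ is \emph{over} a subcomplex $U\subset X$ if its image lies in $U$. A relator cycle of $\Gamma$ is mapped bijectively onto the boundary of a polygon.

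\subsection{Convexity}

A subcomplex of $X$ is \emph{convex} if it contains all geodesics between its vertices, and all polygons whose boundary it contains. Nonempty intersections of convex subcomplexes are convex, hence connected.

By an \emph{$S$-complex} we mean a connected $2$-complex with edges labelled by $S$, with at most one edge of each label at each vertex, whose $2$-cells are attached along distinct closed paths $stst\cdots$ of length $2m_{st}$. It is \emph{locally convex} if every path $sts\cdots$ of length $m_{st}<\infty$ lies on the boundary of a $2$-cell. Reading labels maps any simply connected $S$-complex to $X$.

\begin{lem}\label{lem:tits}
A label preserving map from a locally convex $S$-complex $Z$ to $X$ is an embedding with convex image.
\end{lem}

\begin{proof}
By Tits' theorem \cite[Theorem 3.4.2]{Dav}, any word can be turned into any reduced word for the same element of $W$ by braid moves and deletions of subwords $ss$. Both operations can be applied to a path in $Z$ without moving its endpoints. Hence every geodesic between the images of two vertices is the image of a path joining these vertices. The lemma follows.
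\end{proof}

\begin{defn}
A connected subcomplex $U\subset X$ is \emph{tight} if it contains every polygon of which it contains three consecutive edges. We write $U^+$ for the union of $U$ with all closed edges and polygons meeting it.
\end{defn}

Tight subcomplexes are convex by Lemma \ref{lem:tits}, and their nonempty intersections are tight. A tight subcomplex meets a polygon which it does not contain in an arc of at most two edges, if at all. Polygons are tight, and two distinct polygons meet in at most an edge. A \emph{star} is a vertex $c$ together with some (possibly none) of the edges at $c$. Stars are tight as well.

\begin{lem}\label{lem:tight}
\begin{enumerate}
\item[(a)] The union of two intersecting tight subcomplexes is convex.
\item[(b)] Three pairwise intersecting tight subcomplexes have a common vertex.
\item[(c)] If $U$ is tight then so is $U^+$. In particular every finite set lies in a finite tight subcomplex.
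\end{enumerate}
\end{lem}

\begin{proof}
(a) If five edges of a polygon lie in the union, then three lie in one of the two subcomplexes, which therefore contains the polygon. Apply Lemma \ref{lem:tits}.

(b) By (a), $(U_1\cap U_3)\cup(U_2\cap U_3)$ is connected.

(c) Suppose that a polygon $q$ disjoint from $U$ has consecutive edges $e_1,e_2,e_3$ in $U^+$. Each $e_i$ lies in a polygon $p_i\ne q$ meeting $U$, and $p_1\ne p_2\ne p_3$. By (b), $p_1\cap p_2$ is an edge joining the vertex $e_1\cap e_2$ to $U$. Likewise $p_2\cap p_3$ is an edge joining $e_2\cap e_3$ to $U$. So the boundary of $p_2$ consists of these two edges, $e_2$, and the arc $p_2\cap U$. It has at most five edges, which is absurd.
\end{proof}

\subsection{Lines}

A \emph{line} is a class of edges for the equivalence relation generated by being opposite in a polygon. Its \emph{carrier} $N(L)$ is the union of the edges of $L$ and the polygons containing them. We say that $L$ \emph{passes through} these polygons.

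Build an $S$-complex as follows. Start with an edge of $L$, attach a copy of each polygon containing it, attach a copy of each further polygon along each opposite edge, and continue. In this tree of polygons every alternating path of length three lies in one polygon. By Lemma \ref{lem:tits} it is isomorphic to $N(L)$, and $N(L)$ is tight. Thus the polygons of $N(L)$ meet only along edges of $L$, and any two edges of $L$ are joined by a unique chain of polygons. An \emph{orientation} of $L$ is a choice of directions on its edges which are parallel across each polygon.

\begin{lem}\label{lem:lines}
\begin{enumerate}
\item[(a)] A convex subcomplex containing two edges of $L$ contains the chain of polygons between them.
\item[(b)] If two intersecting tight subcomplexes each contain an edge of $L$, they have an edge of $L$ in common.
\item[(c)] Let distinct lines $L,L'$ pass through a polygon $q$. Then $q$ is the only such polygon. A tight subcomplex $U$ containing an edge of each line contains an edge of each line in $q$.
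\item[(d)] If $Z$ is the carrier of a line other than $L$, or a tight subcomplex without polygons, then $Z\cap N(L)$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The intersection with $N(L)$ is connected. Hence it contains a side of the last polygon of the chain, as well as the last edge. Together these form half of the boundary, so it contains the polygon. Proceed by induction.

(b) By (a) and Lemma \ref{lem:tight}(a), the union contains a chain joining the two edges, and each polygon of the chain lies in one of the two subcomplexes. So some edge of $L$ along the chain lies in both.

(c) If $N(L)$ contained an edge of $L'$ outside $q$, then by (a) it would contain two polygons meeting along an edge of $L'$. This is impossible, so $q$ is unique. Now apply (b) to $U$, $N(L)$ and the line $L'$, and then exchange $L$ and $L'$.

(d) An infinite tight subcomplex of $N(L)$ runs along a side of each of two consecutive polygons, and so contains them both. But $Z$ contains no two polygons meeting along an edge of $L$.
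\end{proof}

\subsection{Fences}

A \emph{flag} is a pair $(w,s)\in W\times S$. We call $w$ its \emph{post} and $\{w,ws\}$ its \emph{cut edge}. For $t\ne s$ with $m_{st}<\infty$, declare
$$
(w,s)\sim(wts,t).
$$
This relation is symmetric. The path $w,wt,wts$ is the \emph{arc} joining the two flags, and $wt$ is its \emph{midpoint}. Thus in a polygon, every path of two edges is an arc, and the two edges adjacent to it are the corresponding cut edges.

\begin{defn}
A \emph{fence} $f$ is a class of flags for the equivalence relation generated by $\sim$. The union of its posts and arcs is denoted $T_f$.
\end{defn}

Develop the relation $\sim$ into an abstract tree of arcs. The edges at the post of a flag $(w,s)$ have distinct labels, all different from $s$, and each is followed, beyond the midpoint, by an edge labelled $s$. So this tree is an $S$-complex with no alternating path of length three. By Lemma \ref{lem:tits} it embeds, and \emph{$T_f$ is a tight tree}. Each vertex of $T_f$ is either the post of exactly one flag of $f$, or a midpoint, of valence two. No cut edge of $f$ lies in $T_f$.

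A polygon containing a cut edge of $f$ meets $T_f$ exactly in an arc, and so contains exactly two cut edges. As $X$ is simply connected, there is a function $\chi_f:W\to\BZ$ which vanishes on $T_f$, increases by $1$ along each cut edge directed away from its post, and is constant along all other edges. It takes only the values $0$ and $1$. Let $Y_f$ be the full subcomplex on $\chi_f^{-1}(0)$, and $O_f$ the full subcomplex on $\chi_f^{-1}(1)\cup T_f$. Both are connected, and both are tight. Indeed, a polygon containing cut edges lies in $O_f$ and meets $Y_f$ in an arc, while a polygon of $Y_f$ meets $O_f$ only in $T_f$.

Two fences \emph{cross} if in some polygon they have distinct arcs with a common vertex. Such fences are distinct.

\begin{lem}\label{lem:cross}
If a cut edge of $f'$ lies in $T_f$, then $f$ and $f'$ cross. If $f$ and $f'$ cross, then $T_f\cap T_{f'}$ is finite and nonempty.
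\end{lem}

\begin{proof}
For the first claim, consider the polygon containing the arc of $f$ through the given edge. For the second, recall that $T_f\cap T_{f'}$ is connected. If the two arcs share an edge, the intersection is this edge: each of its ends is a midpoint for one fence, and the second edge of that fence there is a cut edge of the other. Otherwise the arcs share a post $w$, with flags $(w,s)$ and $(w,t)$, $s\ne t$. A common edge at $w$ is then followed by $s$ in one tree and by $t$ in the other, so the intersection is a star.
\end{proof}

\begin{lem}\label{lem:small}
Let $U$ be tight. If for every fence $f$ either $U\subset Y_f$ or $U\subset O_f$, then $U$ is a polygon or a star.
\end{lem}

\begin{proof}
Suppose that $U$ contains a polygon $p$ and an edge $\{b,b'\}\not\subset p$ with $b\in p$. Let $f$ be the fence having an arc in $p$ with midpoint $b$. Then $p\not\subset Y_f$. On the other hand $\chi_f(b')=0$ and $b'\notin T_f$, so $b'\notin O_f$, a contradiction. Hence if $U$ contains a polygon, it is that polygon.

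Otherwise, suppose that $U$ contains a path $w_0,w_1,w_2,w_3$ without backtracking, with labels $s,t,u$. Let $f$ be the fence of $(w_2,u)$. Since $\chi_f(w_3)=1$ we have $U\subset O_f$. As $\chi_f(w_1)=0$, the vertex $w_1$ lies in $T_f$. So $m_{tu}<\infty$, and $w_1$ is a midpoint whose edges in $T_f$ are labelled $t$ and $u$. For the same reason $w_0\in T_f$, whence $s=u$. Then tightness puts a polygon in $U$. So there is no such path, and $U$ is a star.
\end{proof}

A \emph{lift} $F$ of a fence $f$ is a connected component of the preimage of $T_f$ in $\Gamma$, considered together with $f$. Lifts of $f,f',f_j$ will be denoted $F,F',F_j$. The group $A$ acts on the set of lifts. We write $F(g,s)$ for the lift through $g\in A$ of the fence of $(\pi(g),s)$. Two lifts $F,F'$ \emph{cross} if they intersect and $f,f'$ cross. By Lemma \ref{lem:cross},
\begin{equation}\label{eq:cross}
\text{if an edge }\{g,gs^{\pm1}\}\text{ lies in }F,\text{ then }F(g,s)\text{ crosses }F.
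\end{equation}

\subsection{Separability}

The group $W$ is hyperbolic by Moussong's theorem \cite[Corollary 12.6.3]{Dav}, and it is residually finite, being linear. A subgroup acting cocompactly on a convex subcomplex is quasiconvex. This applies to the stabilizer of a line, acting on its carrier, and to the stabilizer of a fence, acting on its tree, because $W$ has finitely many orbits of flags. We need the following deep facts, about $W$ only.

\begin{thm}\label{thm:HW}
\begin{enumerate}
\item[(a)] \emph{(Haglund--Wise \cite{HW08,HW10})} Quasiconvex subgroups of $W$ are closed in the profinite topology. There is a finite index subgroup $W_*\le W$ such that every quasiconvex subgroup of $W_*$ is a retract of a finite index subgroup of $W$.
\item[(b)] \emph{(Minasyan \cite{Min})} Consequently, a product of two quasiconvex subgroups of $W$ is closed in the profinite topology.
\end{enumerate}
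\end{thm}

\section{A variant of Baumslag's lemma}

Baumslag's lemma says that in a free group, a product $a_0z^{k_1}a_1\cdots z^{k_\ell}a_\ell$ is nontrivial for large $|k_j|$, provided the inner coefficients $a_j$ do not commute with $z$. In other words, they should move each fixed point of $z$ on the boundary off the pair of fixed points. In the version we need, two eigenvectors take the place of the two fixed points. Hermitian products are linear in the second variable.

\begin{lem}\label{lem:baumslag}
For $0\le j\le\ell+1$ let $\xi_j^+,\xi_j^-$ be an orthonormal pair in a finite dimensional Hermitian space. Let $\tau_j(z)$ multiply $\xi_j^\pm$ by $z^{\pm1}$ and fix their orthogonal complement. Let $C_0,\ldots,C_\ell$ be operators whose entries are trigonometric polynomials in some other variables. Suppose that none of the functions $\ip{\xi_j^\eps}{C_j\xi_{j+1}^{\eps'}}$ is identically zero. Then for all signs $\eps_0,\ldots,\eps_{\ell+1}$,
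$$
\ip{\xi_0^{\eps_0}}{C_0\,\tau_1(z)^{\eps_1}C_1\cdots\tau_\ell(z)^{\eps_\ell}C_\ell\,\xi_{\ell+1}^{\eps_{\ell+1}}}
$$
is a nonzero Laurent polynomial in $z$.
\end{lem}

\begin{proof}
The operator $\tau_j(z)^{\eps_j}$ has degree one in $z$, and its leading coefficient is the orthogonal projection on $\xi_j^{\eps_j}$. So the coefficient of $z^\ell$ is $\prod_{j=0}^\ell\ip{\xi_j^{\eps_j}}{C_j\xi_{j+1}^{\eps_{j+1}}}$. Trigonometric polynomials form an integral domain.
\end{proof}

\section{A strategy for embedding Artin groups}\label{sec:strategy}

Let $U$ be tight, and let $\gamma$ be a path over $U$ from a vertex of $F$ to a vertex of $F'$. We call $\gamma$ \emph{degenerate} (with respect to $U,F,F'$) if
\begin{itemize}
\item $F=F'$ or $F$ crosses $F'$, and
\item the endpoints of $\gamma$ can be joined by a path over $U\cap T_f$ followed by a path over $U\cap T_{f'}$.
\end{itemize}

\begin{defn}\label{def:system}
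A \emph{separating system} consists of a finite dimensional orthogonal representation $(\rho,V)$ of $A$ and unit vectors $v_F\in V$, one for each lift of each fence, such that:
\begin{enumerate}
\item $v_{aF}=\rho(a)v_F$ for $a\in A$.
\item $\ip{v_F}{v_{F'}}\ge0$ always, with equality if $F$ and $F'$ cross.
\item Suppose there is a nondegenerate path from $F$ to $F'$ over a polygon or a star. Then $\ip{v_F}{v_{F'}}>0$ if $f\ne f'$, and $\ip{v_F}{v_{F'}}<1$ if $f=f'$.
\end{enumerate}
\end{defn}

The last condition is local, and $\rho$ is not assumed to be faithful. This section is devoted to the following:

\begin{prop}\label{prop:strategy}
If $A$ has a separating system, then $A$ embeds in some $\mathrm O(N)$.
\end{prop}

\subsection{The twists}

For a fence $f$, the elements $w$ with $d(wT_f,T_f)\le R$ form finitely many double cosets of the stabilizer of $f$. By Theorem \ref{thm:HW}(a) there is therefore a finite index normal subgroup $W'\le W$ such that the trees of distinct fences in one $W'$-orbit are at distance greater than $R$. Number the $W'$-orbits of fences $1,\ldots,k$ and call them \emph{colors}. A lift has the color of its fence. Lifts of the same color do not cross. Put $A'=\pi^{-1}(W')$.

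Extend $\rho$ trivially to $V\oplus\BR^k$, and let $\alpha_1,\ldots,\alpha_k$ be the standard basis of $\BR^k$. Let $\theta=(\theta_1,\ldots,\theta_k)\in(\BR/2\pi\BZ)^k$. For $F$ of color $j$, the \emph{twist} $\tau_F$ is the rotation by $\theta_j$ in the plane of $v_F$ and $\alpha_j$. It multiplies
$$
\xi_F^\pm=(v_F\mp \sqrt{-1}\,\alpha_j)/\sqrt2
$$
by $e^{\pm\sqrt{-1}\theta_j}$. If $F$ and $F'$ cross, their planes are orthogonal. So $\tau_{F'}$ commutes with $\tau_F$ and fixes $\xi_F^\pm$.

To the edge of $\Gamma$ from $g$ to $g'=gs^{\pm1}$ attach the operator
$$
C(g,g')=\tau_{F(g,s)}\,\tau_{F(g',s)}^{-1}.
$$
The product of these operators around a relator cycle $g_1,\ldots,g_{2m}$ is trivial. Indeed, let $\tau_j$ be the twist of the lift whose arc is $g_{j-1},g_j,g_{j+1}$. It commutes with $\tau_{j\pm1}$ and $\tau_{j\pm2}$, so
$$
C(g_j,g_{j+1})=\tau_{j-1}\tau_{j+2}^{-1}=(\tau_{j-1}\tau_j\tau_{j+1})(\tau_j\tau_{j+1}\tau_{j+2})^{-1},
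$$
and the product telescopes. Hence the product $C(x,y)$ along a path from $x$ to $y$ depends only on $x$ and $y$. For $a\in A'$ we have $C(ax,ay)=\rho(a)C(x,y)\rho(a)^{-1}$. Therefore
$$
\rho_\theta(a)=C(1,a)\rho(a)
$$
is an orthogonal representation of $A'$.

Let $C_i$ be obtained from $C$ by setting $\theta_j=0$ for $j>i$. Consider the four trigonometric polynomials
$$
\ip{\xi_F^\eps}{C_i(x,x')\xi_{F'}^{\eps'}},\qquad x\in F,\ x'\in F',\ \eps,\eps'=\pm .
$$
By \eqref{eq:cross} they do not depend on $x$ and $x'$. We say that $F$ and $F'$ are \emph{$i$-transverse} if none of the four is identically zero.

\subsection{Blocks}

Fix a color $j$. For $w\in W$, intersect over all fences $f$ of color $j$ the subcomplex $Y_f$ if $\chi_f(w)=0$, and $O_f$ if $\chi_f(w)=1$. The result is a tight subcomplex, the \emph{block of $w$} of color $j$. Since the trees of color $j$ are far apart, all vertices of such a tree $T_f$ have the same block, the \emph{inner block} of $f$. The outer ends of its cut edges also have a common block, the \emph{outer block} of $f$. Both blocks contain $T_f$.

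Let $y$ be a vertex of the block $B$ of $w$. Then $\chi_f(y)=\chi_f(w)$ for all $f$ of color $j$, with at most one exception. An exception $f$ occurs exactly when $y\in T_f$ and $B$ is the outer block of $f$. In this case we say that a vertex $x\in\Gamma$ above $y$ is a \emph{boundary vertex} of $B$, belonging to the lift $F$ of $f$ through $x$, and we put $\eta(x,B)=\tau_F$. For the other vertices $x$ over $B$ put $\eta(x,B)=1$.

If $x$ and $x'$ are joined by a path over $B$, then
\begin{equation}\label{eq:block}
C_j(x,x')=\eta(x,B)\,C_{j-1}(x,x')\,\eta(x',B)^{-1}.
\end{equation}
It suffices to check this for an edge. If neither end is a boundary vertex, no twist of color $j$ occurs on the edge. If both are, the edge lies in one lift $F$ of color $j$. Again no twist of color $j$ occurs, and $\tau_F$ commutes with $C_{j-1}(x,x')$ by \eqref{eq:cross}. If only $x$ is, the edge lies over a cut edge with post $\pi(x)$, and \eqref{eq:block} is the definition of $C$.

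\subsection{A generically faithful family}

\begin{lem}\label{lem:induction}
Let $0\le i\le k$, and let $U$ be a tight subcomplex which lies in a block of color $j$ for every $j>i$. If there is a nondegenerate path over $U$ from $F$ to $F'$, then $F$ and $F'$ are $i$-transverse.
\end{lem}

\begin{proof}
For $i=0$, $U$ is a polygon or a star by Lemma \ref{lem:small}. If $f\ne f'$, these fences have different colors, since both trees meet $U$. So the four products equal $\frac12\ip{v_F}{v_{F'}}>0$. If $f=f'$, they equal $\frac12(\ip{v_F}{v_{F'}}\pm1)\ne0$.

Assume the lemma for $i$. Let $U$ lie in a block of each color $j>i+1$, and let $\gamma$ be a nondegenerate path over $U$ from $x\in F$ to $x'\in F'$. A \emph{decomposition} consists of vertices $y_0,\ldots,y_{\ell+1}$ of $\Gamma$, blocks $B_0,\ldots,B_\ell$ of color $i+1$, and lifts $F_1,\ldots,F_\ell$ of color $i+1$, such that, with $F_0=F$ and $F_{\ell+1}=F'$:
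\begin{enumerate}
\item $y_j\in F_j$ for all $j$. Moreover $y_0$ is joined to $x$ over $U\cap T_f$, and $y_{\ell+1}$ to $x'$ over $U\cap T_{f'}$.
\item $y_j$ is joined to $y_{j+1}$ by a path $\gamma_j$ over $U\cap B_j$.
\item For $1\le j\le\ell$, the blocks $B_{j-1},B_j$ are the inner and outer blocks of $f_j$, in some order.
\item If $y_0$ is a boundary vertex of $B_0$, the lift it belongs to equals or crosses $F$. The same holds for $y_{\ell+1}$, $B_\ell$ and $F'$.
\end{enumerate}
Decompositions exist: whenever $\gamma$ traverses a cut edge of color $i+1$, break it at the post. Choose one with $\ell$ minimal. We claim that each $\gamma_j$ is nondegenerate with respect to $U\cap B_j,F_j,F_{j+1}$.

If $\ell=0$ and $\gamma_0$ is degenerate, then so is $\gamma$, by (1). Suppose that $\ell\ge1$ and $\gamma_0$ is degenerate. Then $F_1$ equals or crosses $F$. Also some vertex $y\in F\cap F_1$ is joined to $y_0$ over $U\cap T_f$, and to $y_1$ over $U\cap T_{f_1}\subset U\cap B_1$. Replace $y_0$ by $y$ and delete $y_1,F_1,B_0$. This gives a shorter decomposition. The case of $\gamma_\ell$ is symmetric.

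Finally suppose that $\gamma_j$ is degenerate with $0<j<\ell$. The lifts $F_j,F_{j+1}$ have the same color, so they are equal, and $B_{j-1}=B_{j+1}$. The vertices $y_j,y_{j+1}$ are joined over $U\cap T_{f_j}\subset U\cap B_{j-1}$. Hence $y_{j-1}$ is joined to $y_{j+2}$ over $U\cap B_{j-1}$, and we can delete $y_j$ and $y_{j+1}$. This proves the claim.

By induction, applied to the subcomplexes $U\cap B_j$, each pair $F_j,F_{j+1}$ is $i$-transverse. By \eqref{eq:block} and (3),
\begin{multline*}
C_{i+1}(y_0,y_{\ell+1})=\eta(y_0,B_0)\,C_i(y_0,y_1)\,\tau_{F_1}^{\pm1}\,C_i(y_1,y_2)\cdots\\
\cdots\tau_{F_\ell}^{\pm1}\,C_i(y_\ell,y_{\ell+1})\,\eta(y_{\ell+1},B_\ell)^{-1}.
\end{multline*}
Put $z=e^{\sqrt{-1}\theta_{i+1}}$. By (4), the two outer factors multiply $\xi_F^\pm$ and $\xi_{F'}^\pm$, respectively, by powers of $z$. The operators $C_i$ do not involve $z$. Lemma \ref{lem:baumslag} shows that $F$ and $F'$ are $(i+1)$-transverse.
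\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strategy}]
Suppose that $a\in A'$ and $\rho_\theta(a)=1$ for all $\theta$. Let $s\in S$ and $F=F(1,s)$. Then
$$
\ip{\xi_F^+}{C(1,a)\xi_{aF}^-}=\ip{\xi_F^+}{\rho_\theta(a)\xi_F^-}=0,
$$
so $F$ and $aF$ are not $k$-transverse. For $i=k$, Lemma \ref{lem:induction} applies to every tight $U$. As $F$ and $aF$ have the same color, we conclude: if $1$ and $a$ are joined over $U$, then $aF=F$ and they are joined over $U\cap T_f$.

Start with $U=X$ and apply this to each $s\in S$ in turn. Then $1$ and $a$ are joined over the intersection of the trees of all the flags $(1,s)$. This intersection is connected and contains no edge at $1$, so it is a single vertex. Hence $a=1$.

Thus for $a\ne1$ the set $\{\theta:\rho_\theta(a)=1\}$ is a proper analytic subset of the torus, and so is closed and nowhere dense. By Baire's theorem some $\rho_\theta$ is faithful on $A'$. The induced representation of $A$ is faithful, orthogonal and finite dimensional.
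\end{proof}

\section{Homomorphisms to the local groups}\label{sec:local}

We now prepare the construction of a separating system. Throughout this section $U$ is a polygon or a star, and $f,f'$ are equal or crossing fences whose trees $T,T'$ meet $U$. By Lemma \ref{lem:tight}(b) there is a vertex $o\in U\cap T\cap T'$. If $U$ is a star whose center lies in $T\cap T'$, we take $o$ to be the center. Fix $\tilde o\in\pi^{-1}(o)$, and let $F,F'$ be the lifts of $f,f'$ through $\tilde o$.

By a \emph{local group} we mean a finitely generated free group with a chosen basis, or the product of such a group with $\BZ$. For a local group $Q$ and a subset $I$ of the basis, $Q_I$ is the subgroup generated by $I$.

\begin{prop}\label{prop:local}
There are a local group $Q$, subsets $I,J$ of its basis (equal if $f=f'$), a finite index subgroup $W_0\le W$, and a homomorphism $h$ from $A_0=\pi^{-1}(W_0)$ to $Q$, with the following properties.
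\begin{enumerate}
\item[(a)] Let $a\in A_0$. If $aF=F$ then $h(a)\in Q_I$. If $aF'=F'$ then $h(a)\in Q_J$. If $F$ meets $aF'$ then $h(a)\in Q_IQ_J$.
\item[(b)] If $w\in W_0$ and $wT$ meets $T$, then $wf=f$. The same holds for $T'$ and $f'$.
\item[(c)] Let $a\in\ker\pi$, and suppose that $\tilde o$ is joined to $a\tilde o$ over $U$. If $h(a)\in Q_IQ_J$, then these vertices are joined by a path over $U\cap T$ followed by a path over $U\cap T'$.
\end{enumerate}
\end{prop}

\subsection{Weightings}

A \emph{weighting} assigns an element $\lambda(w,w')\in Q$ to every ordered pair of adjacent vertices of $X$, subject to one condition: from any vertex of a polygon, the products along the two paths to the opposite vertex are equal. We do not require that $\lambda(w',w)=\lambda(w,w')^{-1}$.

Give the edge of $\Gamma$ from $g$ to $gs$ the weight $\lambda(\pi(g),\pi(gs))$, and give the reversed edge the inverse weight. The weight of a path in $\Gamma$ then depends only on its endpoints. If $\lambda$ is $W_0$-invariant, the weight $h(a)$ of a path from $\tilde o$ to $a\tilde o$ defines a homomorphism $h:\pi^{-1}(W_0)\to Q$.

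The model is a single polygon $p=c\langle s,t\rangle$, with $m=m_{st}$. Number its edges cyclically modulo $2m$, so that the edges $-1,0,1,2$ are
$$
\{cst,cs\},\quad \{cs,c\},\quad\{c,ct\},\quad\{ct,cts\}.
$$
Let $A_{st}$ be the Artin group on $s,t$, and $P$ the kernel of its map to the dihedral group $\langle s,t\rangle\le W$. For $w$ in the dihedral group, let $\bar w\in A_{st}$ be given by a reduced word for $w$. Put
$$
\lambda_p(cw,cwu)=\bar w\,u\,\overline{wu}^{\,-1}\in P,\qquad u\in\{s,t\}.
$$
This is a weighting of $p$. The weight of a path over $p$ which starts and ends above $c$ is the element of $P$ that it spells.

An edge traversed away from $c$ has weight $1$. Let $\mu_j$ be the weight of edge $j$ traversed towards $c$. It is $\bar wu^2\bar w^{-1}$, where $u$ is the label and $cw$ is the end nearer to $c$. The braid relation shows that $\mu_j$ and $\mu_{j+m}$ are conjugate in $P$, and that
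\begin{equation}\label{eq:mu}
\mu_0=\mu_m,\qquad \mu_{-1}=\mu_m\mu_{m-1}\mu_m^{-1}.
\end{equation}
The group $P$ is the fundamental group of the complement of $m$ lines through the origin of $\mathbb C^2$, and has the standard presentation (see \cite{Sal})
\begin{equation}\label{eq:P}
P=\langle\mu_1,\ldots,\mu_m\mid \mu_m\cdots\mu_1\text{ is central}\rangle .
\end{equation}
Hence $P$ is the product of $\BZ$ with the free group on any $m-1$ of these generators.

\subsection{A weighting supported on finitely many lines}

\begin{lem}\label{lem:weighting}
There are $Q,I,J$ as above, a finite set $\mathcal L$ of oriented lines whose carriers meet $U$, and a weighting $\lambda_0$ of $X$ such that:
\begin{enumerate}
\item[(i)] All weights are $1$, except that an edge $e$ of a line of $\mathcal L$, traversed backwards, has a weight $\mu(e)$. Along each line the elements $\mu(e)$ are conjugate.
\item[(ii)] The weights of the edges of $T$ lie in $Q_I$, and those of $T'$ in $Q_J$.
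\item[(iii)] A path over $U$ from $\tilde o$ to a vertex above $o$ has its endpoint determined by its weight. Every element of $Q_I$ is the weight of such a path over $U\cap T$, and every element of $Q_J$ is the weight of such a path over $U\cap T'$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a polygon \emph{busy} if at least two lines of $\mathcal L$ pass through it. In a polygon through which just one passes, the weighting condition holds as soon as $\mu$ takes the same value on the two edges of that line. So we prescribe the weights on $U$ and on the busy polygons, and extend $\mu$ along each line by keeping it constant across the other polygons. This is possible because carriers are trees of polygons.

We will use that, by Lemma \ref{lem:lines}(a,b), the tree $T$ has at most one edge on any line, and that this edge lies in $U$ if the line has an edge in $U$. The same holds for $T'$.

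\medskip
\noindent\textbf{Case I:} $U$ is a polygon $p$. Take $c=o$ and $Q=P$, with basis $\{\mu_j:1\le j\le m,\ j\ne3\}$. Let $\mathcal L$ consist of the $m$ lines through $p$, oriented away from $c$, and put $\lambda_0=\lambda_p$ on $p$. By Lemma \ref{lem:lines}(c), $p$ is the only busy polygon.

The path $T\cap p$ contains $c$ and has at most two edges, so these are among the edges $-1,0,1,2$. By \eqref{eq:mu}, their weights generate $Q_I$ for a subset $I\subset\{\mu_{m-1},\mu_m,\mu_1,\mu_2\}$. This is a subset of the basis, as $m\ge5$. Define $J$ in the same way. Properties (i)--(iii) follow.

\medskip
\noindent\textbf{Case II:} $U$ is a star with center $c$ and edges $\{c,cs\}$, $s\in S_0$. Let $Q$ be free on $\{x_s:s\in S_0\}$. Put in $\mathcal L$ the line of each edge $\{c,cs\}$ of $U$, oriented away from $c$, and give this edge the value $\mu=x_s$. Let $I$ and $J$ correspond to the edges of $U$ lying in $T$ and $T'$. Then (iii) holds, since the path spelling $s^{2n}$ from a vertex above $c$ has weight $x_s^n$.

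For each polygon $p=c\langle s,t\rangle$ with $s,t\in S_0$ we add one \emph{auxiliary line}, oriented away from $c$. It is the line of the edges $j$ and $j+m$ of $p$, where $j$ is chosen as follows.
\begin{itemize}
\item If $o\ne c$ and $o\in p$, name the generators so that $o=ct$, and take $j=m-1$.
\item Otherwise take $j=3$.
\end{itemize}
By \eqref{eq:P} there is a homomorphism $P\to Q$ with
$$
\mu_m\mapsto x_s,\qquad\mu_1\mapsto x_t,\qquad\mu_j\mapsto x_s^{-1}x_t^{-1},
$$
which kills the remaining generators. On $p$, let $\lambda_0$ be the image of $\lambda_p$. It agrees with the weights already given on $U$, and is supported on the three chosen lines.

We check that these are the only busy polygons, and that no further line of $\mathcal L$ passes through them. The subcomplex $E=\{c\}^+$ is tight, and its polygons meet one another only in edges at $c$, or in $c$ itself. By Lemma \ref{lem:lines}(a), the edges in $E$ of an auxiliary line are just its two edges in $p$. Similarly, those of the line of $\{c,cs\}$ are this edge and the edges opposite to it. This settles the polygons containing $c$.

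Suppose that a polygon $q$ not containing $c$ is busy. By Lemma \ref{lem:lines}(c), $q\cap E$ consists of two adjacent edges, both on lines of $\mathcal L$. They belong to different polygons of $E$, so they meet at a neighbor of $c$, and each has number $2$ or $-1$ in its polygon. Since $m\ge5$, the only edges of $\mathcal L$ with these numbers are the edges $\{cs,cst\}$ coming from the first rule, where $o=ct$. There is at most one of these at each neighbor of $c$, a contradiction. Thus $\lambda_0$ is defined, and (i) holds.

For (ii) it remains to show that $T$ has no edge on the auxiliary line of a polygon $p$; the argument for $T'$ is the same. By Lemma \ref{lem:lines}(b), applied to $T$ and $E$, such an edge would lie in $p$. Under the first rule $T\cap p$ contains $o=ct$, so its edges are among $0,1,2,3$, whereas the auxiliary edges are $m-1$ and $2m-1$. Under the second rule we have $c\in T$. This is clear if $o=c$. If $o\notin p$, then by Lemma \ref{lem:tight}(b) the connected set $T\cap U$ contains a vertex of $p$ as well as $o$, and hence contains $c$. So the edges of $T\cap p$ are among $-1,0,1,2$, whereas the auxiliary edges are $3$ and $m+3$. As $m\ge 5$, there is no coincidence in either case.
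\end{proof}

\subsection{Making the weighting periodic}

The weighting $\lambda_0$ gives a homomorphism on $\ker\pi$, which in general has infinite index. To obtain one on a finite index subgroup, we close the lines up in a finite complex.

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $Z_1,\ldots,Z_n$ be the carriers of the lines of $\mathcal L$, together with $T$ and $T'$ (listed once if $f=f'$). They are tight and meet $U$. Their pairwise intersections are finite, by Lemmas \ref{lem:lines}(d) and \ref{lem:cross}. Choose a finite tight $D_0$ containing $U$ and all these intersections, and put $D=D_0^+$.

A polygon $q$ which meets $Z_i$ and $Z_j$, $i\ne j$, lies in $D$. For otherwise $q$ is disjoint from $D_0$. Then the convex subcomplexes $D_0\cup Z_i$ and $q\cup Z_j$ intersect in the disjoint union of the nonempty sets $D_0\cap Z_j$ and $Z_i\cap q$, which is impossible. It follows that
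$$
Z=D\cup Z_1\cup\cdots\cup Z_n
$$
is locally convex: a polygon not in $D$ meets at most one $Z_i$, so if it has five edges in $Z$ it lies in that $Z_i$.

\medskip
\noindent\emph{A finite complex.} Choose a finite index normal subgroup $W_1$ of $W$, contained in $W_*$, whose nontrivial elements move every vertex by more than $\operatorname{diam}D+2R$. Let $H_i\le W_1$ be the stabilizer of the oriented line or of the fence defining $Z_i$. It acts freely and cocompactly on $Z_i$, and $D\cap Z_i$ embeds in $H_i\backslash Z_i$. Glue each $H_i\backslash Z_i$ to $D$ along $D\cap Z_i$, to obtain a finite $S$-complex $\bar Z$.

A path of length at most $R$ in $\bar Z$ lifts to $Z$ if it meets $D$, and to some $Z_i$ otherwise. So $\bar Z$ is locally convex. By Lemma \ref{lem:tits}, its universal cover is a convex subcomplex $Z^*\subset X$, which we position so that it contains $Z$. The deck group $K$ preserves labels, so it is a subgroup of $W$, and it is quasiconvex. It lies in $W_1$, because $\bar Z$ maps to $W_1\backslash X$.

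By Theorem \ref{thm:HW}(a) there is a finite index subgroup $W_0\le W$ which contains $K$ and retracts onto it. The elements $w$ for which $wZ^*$ meets $Z^*$ form finitely many double cosets of $K$. So, after shrinking $W_0$, we have
\begin{equation}\label{eq:disjoint}
wZ^*\cap Z^*=\emptyset\qquad\text{for }w\in W_0\setminus K.
\end{equation}

\medskip
\noindent\emph{Weights on $\bar Z$.} Call an edge of $\bar Z$ \emph{marked} if it is the image of an edge of a line $L\in\mathcal L$. Marked edges are oriented. On those in $D$ keep the value of $\mu$. To each of the others assign one of the values taken by $\mu$ on $L$.

Let $q$ be a polygon of $\bar Z$ which is not in $D$. It has exactly two marked edges $e,e'$, coming from one line, so $\mu(e)=u\mu(e')u^{-1}$ for some $u\in Q$. At most two edges of $q$ lie in $D$. Hence we can choose a pair of opposite unmarked edges of $q$ outside $D$. They lie in no other polygon of $\bar Z$, and not in the image of $T$ or $T'$. Put $\delta=u$ on both of them, when traversed from $e$ towards $e'$, and $\delta=u^{-1}$ in the other direction. Do this for every such $q$, and put $\delta=1$ on all remaining edges. The product of $\delta$ around any polygon of $\bar Z$ is trivial.

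Define $\lambda=\mu(e)$ on a marked edge $e$ traversed backwards, and $\lambda=\delta$ otherwise. On $D$ we have $\lambda=\lambda_0$. In a polygon $q$ as above, each half of the boundary contains one of $e,e'$. If these are traversed forwards, the two halves have equal weights because $\delta$ is trivial around $q$. If they are traversed backwards, equality of the weights is the relation $\mu(e)u=u\mu(e')$. So $\lambda$ satisfies the weighting condition on $\bar Z$.

\medskip
\noindent\emph{Extension to $X$.} Pull $\delta$, $\lambda$ and the marking back to $Z^*$. Since $Z^*$ is simply connected, $\delta(w,w')=\psi(w)^{-1}\psi(w')$ for a $Q$-valued function $\psi$ on its vertices. As $\delta$ is $K$-invariant, there is a homomorphism $\varphi:K\to Q$ with $\psi(\kappa w)=\varphi(\kappa)\psi(w)$ for $\kappa\in K$. Extend $\varphi$ to $W_0$ using the retraction. By \eqref{eq:disjoint}, and since $W_0$ acts freely on vertices, $\psi$ extends to a $\varphi$-equivariant function on $W$. This extends $\delta$ to a $W_0$-invariant function on the directed edges of $X$, trivial around every polygon.

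Extend $\lambda$ invariantly to $W_0Z^*$, and put $\lambda=\delta$ on the other edges. A polygon containing a marked edge of $wZ^*$ lies in $wZ^*$, because $Z$ contains the whole carriers. On the remaining polygons $\lambda=\delta$. Hence $\lambda$ is a $W_0$-invariant weighting of $X$. Let $h$ be the associated homomorphism.

An edge of $T$ has its original weights if its image lies in $D$, and trivial weights otherwise. So all weights on $W_0T$ lie in $Q_I$, and likewise those on $W_0T'$ lie in $Q_J$. This proves (a): for instance, if $F$ meets $aF'$, then $\tilde o$ is joined to $a\tilde o$ by a path over $T$ followed by one over $\pi(a)T'$.

For (b), let $T=Z_i$, and suppose that $y$ and $wy$ are vertices of $T$, with $w\in W_0$. By \eqref{eq:disjoint} we have $w\in K$. Since $H_i\backslash T$ embeds in $\bar Z$, it follows that $wy\in H_iy$. So $w\in H_i$, and $w$ preserves $f$.

Finally $\lambda=\lambda_0$ on $U$, so (c) follows from Lemma \ref{lem:weighting}(iii).
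\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

By Proposition \ref{prop:strategy} it is enough to find a separating system. We first turn the subgroups of a local group into vectors.

\begin{lem}\label{lem:vectors}
Let $Q$ be a local group and $I,J$ subsets of its basis.
\begin{enumerate}
\item[(a)] There are a finite dimensional orthogonal representation $\omega$ of $Q$ and a nonzero $Q_I$-fixed vector $v$ such that $\omega(q)v\ne\pm v$ for $q\notin Q_I$.
\item[(b)] There are a finite dimensional orthogonal representation $\omega$ of $Q$, a $Q_I$-fixed vector $v$ and a $Q_J$-fixed vector $v'$ such that $\ip{v}{\omega(q)v'}=0$ if and only if $q\in Q_IQ_J$.
\end{enumerate}
\end{lem}

\begin{proof}
Free groups embed in $\mathrm{SO}(3)$ and $\BZ$ embeds in $\mathrm{SO}(2)$, so $Q$ has a faithful representation $\sigma$ in $\mathrm O(5)$. Let $r_I:Q\to Q_I$ be the retraction which kills the other basis elements and the factor $\BZ$.

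For (a), let $Q$ act on $M_5(\BR)\oplus\BR$ by $\omega(q)(M,t)=(\sigma(q)M\sigma(r_I(q))^{-1},t)$, and take $v=(\mathrm{Id},1)$.

For (b), put $d(q)=r_I(q)\,r_{I\cap J}(q)^{-1}r_J(q)\in Q_IQ_J$. For $a\in Q_I$ and $b\in Q_J$ we have $r_J(a)=r_{I\cap J}(a)$ and $r_I(b)=r_{I\cap J}(b)$, whence $d(aqb)=a\,d(q)\,b$. Therefore the function
$$
\phi(q)=\|\sigma(q)-\sigma(d(q))\|^2,
$$
with the Hilbert--Schmidt norm, is left $Q_I$-invariant and right $Q_J$-invariant, and it vanishes exactly on $Q_IQ_J$. It is a polynomial in the entries of finitely many orthogonal representations of $Q$. So it is a matrix coefficient $\ip{v}{\omega(q)v'}$ of a finite dimensional orthogonal representation. Averaging $v$ and $v'$ over the compact closures of $\omega(Q_I)$ and $\omega(Q_J)$ does not change $\phi$, and makes them fixed.
\end{proof}

A \emph{configuration} is a triple $(U,f,f')$, where $U$ is a polygon or a star which meets $T_f$ and $T_{f'}$. There are finitely many configurations modulo $W$. For each one we construct a finite index subgroup $A_0\le A$, a finite dimensional orthogonal representation of $A_0$, and $A_0$-equivariant vectors $u_E$, indexed by all lifts $E$ of all fences, such that:
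\begin{itemize}
\item[($*$)] Crossing lifts have orthogonal vectors. If lifts $E,E'$ of $f,f'$ are joined by a nondegenerate path over $U$, then $\ip{u_E}{u_{E'}}\ne0$ when $f\ne f'$, and $u_E\ne\pm u_{E'}$ when $f=f'$.
\end{itemize}
Vectors which are not specified below are zero.

\medskip
\noindent\textbf{Case I:} $f\ne f'$ and the two fences do not cross. For $f_1,f_2\in\{f,f'\}$, the set of $w\in W$ such that $wf_2$ crosses $f_1$ is a finite union of double cosets of the two stabilizers, and it does not contain $1$. By Theorem \ref{thm:HW}(b), some finite index subgroup $W_0$ misses all these sets. Take $A_0=\pi^{-1}(W_0)$ and the trivial representation on $\BR$. Put $u_E=1$ for the lifts of the fences in $W_0f\cup W_0f'$. Then ($*$) holds.

\medskip

In the other two cases take $Q,I,J,A_0,h,F,F'$ from Section \ref{sec:local}. Consider a nondegenerate path over $U$ from a lift $E$ of $f$ to a lift $E'$ of $f'$. Extend it over $U\cap T_f$ and over $U\cap T_{f'}$ so that both its ends lie above $o$; it remains nondegenerate. After a translation by $\ker\pi\le A_0$, it runs from $\tilde o$ to $a\tilde o$ with $a\in\ker\pi$, and $E=F$, $E'=aF'$. Then
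\begin{equation}\label{eq:out}
h(a)\notin Q_IQ_J .
\end{equation}
Indeed, otherwise Proposition \ref{prop:local}(c) would give the second condition in the definition of a degenerate path. In particular $E$ and $E'$ would intersect, which gives the first.

\medskip
\noindent\textbf{Case II:} $f=f'$. Take $\omega,v$ from Lemma \ref{lem:vectors}(a), and put $u_{aF}=\omega(h(a))v$ for $a\in A_0$. This is well defined by Proposition \ref{prop:local}(a). No two lifts in $A_0F$ cross, by Proposition \ref{prop:local}(b). The rest of ($*$) follows from \eqref{eq:out}. Note that $u_F\ne0$.

\medskip
\noindent\textbf{Case III:} $f$ crosses $f'$. By Proposition \ref{prop:local}(b), the orbits $A_0F$ and $A_0F'$ are distinct, and neither contains a crossing pair. Take $\omega,v,v'$ from Lemma \ref{lem:vectors}(b), and put
$$
u_{aF}=\omega(h(a))v,\qquad u_{aF'}=\omega(h(a))v',\qquad a\in A_0 .
$$
By Proposition \ref{prop:local}(a) these vectors are well defined, and $\ip{u_F}{u_{aF'}}=0$ whenever $F$ crosses $aF'$. The rest of ($*$) follows from \eqref{eq:out}.

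\medskip

It remains to assemble these data. Replace each $u_E$ by $u_E\otimes u_E$. All inner products become nonnegative and crossing lifts remain orthogonal. The inner products which ($*$) requires to be nonzero become positive, and the vectors which it requires to differ remain distinct. Next induce the representation from $A_0$ to $A$, and assign to $E$ the vector
$$
\sum_{a\in A/A_0}a\cdot(u_{a^{-1}E}\otimes u_{a^{-1}E}).
$$
These vectors are $A$-equivariant. Their inner products are sums of nonnegative terms, so the properties just listed persist, now for all $W$-translates of the configuration.

Finally take the direct sum over representatives of the finitely many orbits of configurations. By Case II every lift receives a nonzero vector, and we normalize it to a unit vector $v_E$. Lifts of the same fence are $A$-translates of one another, so their vectors are scaled equally, and distinct ones remain distinct. All three conditions of Definition \ref{def:system} hold. Proposition \ref{prop:strategy} now embeds $A$ in $\mathrm O(N)$. \qed

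\end{document}
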